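\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title[Hartogs extension into complete K\"ahler manifolds]
{Hartogs extension into complete K\"ahler manifolds and the structure of complete K\"ahler domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
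We prove that a holomorphic map from a domain in a Stein manifold into an arbitrary complete K\"ahler manifold extends to the envelope of holomorphy outside a closed pluripolar set. It follows that every domain admitting a complete K\"ahler metric is a pseudoconvex domain with a closed pluripolar set removed, and that the metric extends across this set as a closed positive current. Nothing is assumed about the boundary, the curvature or the K\"ahler class. An example shows that the removed set need not be complete pluripolar.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec-intro}

We use the normalization $dd^c=\sqrt{-1}\,\partial\bar\partial$, with $d^c=\frac{\sqrt{-1}}2(\bar\partial-\partial)$, and for a real function $u$ we put
\[
 P(u)=du\wedge d^cu=\sqrt{-1}\,\partial u\wedge\bar\partial u .
\]
The unit disc is $\D$, and \emph{pluripolar} means locally pluripolar. A domain in a complex manifold is a \emph{complete K\"ahler domain} if it admits some complete K\"ahler metric. For a domain $\Omega\subset\PP^n$, the group $H^{p,q}_{(2)}(\Omega)$ is the $L^2$ Dolbeault cohomology of the maximal $\bar\partial$, taken in the Fubini--Study metric.

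Complete K\"ahler domains are the domains to which Demailly's $L^2$ existence theorem \cite{Dem82} applies. They are the setting of J.~Chen's vanishing theorem \cite[Theorem 1.2]{Ch26}, which answers a question of Shaw on projective Hartogs triangles. One would like to know what these domains are.

This problem goes back to Grauert \cite{Gra56}. He showed that a pseudoconvex domain remains complete K\"ahler after an analytic subset is removed, and that a complete K\"ahler domain with real analytic boundary is pseudoconvex. Ohsawa \cite{Oh80a} weakened the boundary condition to $C^1$. Diederich--Pflug \cite{DP81} weakened it to the requirement that the domain be the interior of its closure. Thin complements have been treated under regularity assumptions. A set with complete K\"ahler complement is complex analytic if it is a $C^1$ submanifold of real codimension two (Ohsawa \cite{Oh80b}), or a real analytic set of real codimension at least three (Diederich--Forn\ae ss \cite{DF82a}). There are also smooth examples that are not complex analytic \cite{DF82b}, and these are pluripolar. The results just quoted lead to the following question.

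\begin{question}\label{ques}
\begin{enumerate}[\rm(1)]
\item Is every complete K\"ahler domain obtained from a pseudoconvex domain by removing a closed pluripolar set?
\item More generally, does the Hartogs extension theorem hold, up to such a set, for maps into any complete K\"ahler manifold?
\end{enumerate}
\end{question}

The $L^2$ method, including the extension theorem of Chen--Wu--Wang \cite{CWW15} on complete K\"ahler domains, does not by itself answer (1). Indeed, every closed polar set is removable for the $L^2$ $\bar\partial$-equation, and polar sets need not be pluripolar. As for (2), Griffiths \cite{Gri71} and Shiffman \cite{Shi71} proved Hartogs extension into complete Hermitian manifolds of nonpositive holomorphic sectional curvature. After work of Siu \cite{Siu75}, Ivashkovich \cite{Iv92} proved meromorphic extension into compact K\"ahler manifolds, and his method also covers disc-convex ones. It rests on the compactness of families of discs of bounded area. In a general complete K\"ahler manifold such discs can escape to infinity.

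We answer both parts of Question \ref{ques} affirmatively.

\begin{theorem}\label{thm-maps}
Let $(M,\omega_M)$ be a complete K\"ahler manifold. Let $\Omega$ be a domain in a Stein manifold, with envelope of holomorphy $\widetilde\Omega$. Then every holomorphic map $f:\Omega\to M$ extends to a holomorphic map
\[
 \widetilde f:\widetilde\Omega\setminus E\longrightarrow M,
\]
where $E\subset\widetilde\Omega$ is closed and pluripolar. Moreover, $\widetilde f^*\omega_M$ has locally finite mass near $E$, and its trivial extension is a closed positive current on $\widetilde\Omega$.
\end{theorem}

The same argument, applied to the identity map, gives the structure of complete K\"ahler domains in any ambient manifold.

\begin{theorem}\label{thm-domains}
Let $\Omega$ be a domain in a complex manifold $X$, and let $\omega$ be a complete K\"ahler metric on $\Omega$. Then there is a locally Stein domain $D$ with $\Omega\subset D\subset X$ such that $D\setminus\Omega$ is pluripolar and $\omega$ extends to a closed positive current on $D$.
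\end{theorem}

Since $D\subset\overline\Omega$, this contains the theorems of Grauert, Ohsawa and Diederich--Pflug on pseudoconvexity. In Stein manifolds it takes the following form.

\begin{corollary}\label{cor-stein}
Let $\Omega$ be a complete K\"ahler domain in a connected Stein manifold $X$ of dimension at least two. Then the envelope of holomorphy $\widetilde\Omega$ is a subdomain of $X$, and $\widetilde\Omega\setminus\Omega$ is pluripolar. In particular, if $X\setminus\Omega$ is compact, then it is pluripolar.
\end{corollary}

In $\PP^n$, it reduces the $L^2$ theory of the domains in \cite{Ch26} to the pseudoconvex case, where Takakura \cite{Ta26} has determined the diagonal groups.

\begin{corollary}\label{cor-proj}
Let $\Omega\subset\PP^n$ be a complete K\"ahler domain, where $n\geq2$. Then the domain $D$ of Theorem \ref{thm-domains} is either Stein or equal to $\PP^n$, and $H^{p,q}_{(2)}(\Omega)=H^{p,q}_{(2)}(D)$ for all $p,q$. For $1\leq p\leq n$, we have $H^{p,p}_{(2)}(\Omega)=0$ if and only if $\PP^n\setminus\Omega$ is not pluripolar.
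\end{corollary}

The main difficulty is that the K\"ahler form is not known in advance to have a potential near the boundary, or an integral class. There is thus no line bundle on which to solve $\bar\partial$. Our strategy is to continue the map along a family of discs, and to attach to each resulting Riemann surface the minimum of an energy
\[
 \int \eps^{-1}P(v)+v^2\omega-2v\sigma ,
\]
where $\sigma$ is a fixed bump form. We prove that the limit of this minimum as $\eps\to0$ is a subharmonic function of the parameter (Lemma \ref{lem-energy}). This limit is nonpositive, and it is negative on parabolic surfaces of finite area. The maximum principle then spreads finiteness of area through the family. The idea of varying an extremal energy over a family goes back to Yamaguchi \cite{Ya89}. For pluripolarity we use a capacity estimate of the kind proved by Vigny \cite{Vi07} for the complex Sobolev space of Dinh--Sibony \cite{DS06}.

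The complement of a closed complete pluripolar set in a Stein manifold is complete K\"ahler (see \cite{DF82a,Col90}). So the exceptional sets above do occur, and one might expect them always to be complete pluripolar. This is false.

\begin{theorem}\label{thm-sharp}
There is a smooth simple closed curve $E\subset\C^2$ that bounds an analytic disc and has complete K\"ahler complement. Thus the set $D\setminus\Omega$ in Theorem \ref{thm-domains} need not be complete pluripolar, even locally.
\end{theorem}

\begin{remark}
Neither hypothesis on $M$ in Theorem \ref{thm-maps} can be dropped. A Hartogs figure carries an incomplete K\"ahler metric and a complete Hermitian metric, and its identity map has no such extension. We do not determine exactly which pluripolar sets occur in Theorem \ref{thm-domains}. By \cite{DF82a}, a real analytic closed curve in $\C^2$ does not.
\end{remark}

Section \ref{sec-energy} sets up the family of Riemann surfaces and proves the energy estimate. Section \ref{sec-proofs} deduces Theorems \ref{thm-maps} and \ref{thm-domains} and their corollaries. Section \ref{sec-example} contains the proof of Theorem \ref{thm-sharp}.

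\section{Energy estimate on the domain of existence}\label{sec-energy}

\subsection{Standard facts and the local statement}\label{subsec-facts}
We use the following results. General references are \cite{Dem12} and, for polar sets, \cite{AG01}.

\begin{enumerate}[\rm(F1)]
\item A complete Hermitian manifold $(N,g)$ has a smooth exhaustion function $s\geq0$ with $P(s)\leq g$.
\item (Richberg \cite{Ri68}.) Let $u$ be continuous with $dd^cu\geq\gamma$, where $\gamma$ is a continuous real $(1,1)$-form. For any Hermitian metric $g$ there is a smooth $\widetilde u$ with $|\widetilde u-u|\leq1$ and $dd^c\widetilde u\geq\gamma-g$.
\item Pluripolar sets are polar. A closed polar set in a domain of $\C^n$ has zero $(2n-1)$-dimensional Hausdorff measure and does not disconnect the domain. It meets almost every complex line of a given direction in a polar set. It is removable for bounded holomorphic functions, for subharmonic functions bounded above, and for functions with square integrable gradient.
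\item A pluripolar set in $\C^n$ lies in the $-\infty$ set of a plurisubharmonic function $\not\equiv-\infty$ on $\C^n$ (Josefson \cite{Jo78}). The Bedford--Taylor capacity is continuous along increasing sequences of Borel sets, and Borel sets of capacity zero are pluripolar \cite{BT82}.
\item (Docquier--Grauert \cite{DG60}.) A Riemann domain over a ball is Stein if every open embedding of a Hartogs figure into it extends holomorphically to the polydisc. A locally Stein Riemann domain over a Stein manifold is Stein.
\end{enumerate}

Fix a complete K\"ahler manifold $(M,\omega_M)$, and a smooth exhaustion $r_M\geq0$ with $P(r_M)\leq\omega_M$. We call $f$ \emph{admissible on $X$} if it is a holomorphic map $X\setminus E\to M$, where $E$ is closed and pluripolar, and $f^*\omega_M$ has locally integrable coefficients on $X$ and defines a closed current there. We identify admissible maps that agree off a closed pluripolar set. By (F3), admissible maps obey the identity theorem.

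The main theorems will follow from this local statement.

\begin{proposition}\label{prop-local}
Let $G_0\subset\C^{n-1}$ be a ball, where $n\geq2$, and let $A=\{a<|w|<1\}$ with $0<a<1$. Let $f:G_0\times A\to M$ be holomorphic. Suppose that $f$ extends admissibly from $U\times A$ to $U\times\D$ for some nonempty open set $U\subset G_0$. Then $f$ extends admissibly to $G_0\times\D$.
\end{proposition}

The proof occupies the rest of this section and Subsections \ref{subsec-polar} and \ref{subsec-pluripolar}. Fix concentric balls $G'\Subset G\Subset G_1\Subset G_0$ with $G'\cap U\neq\emptyset$, and shrink $U$ to a ball in $G'$. By the identity theorem, it suffices to extend $f$ to $G'\times\D$.

\subsection{A family of Riemann surfaces}\label{subsec-family}
Consider the \'etale space of germs of holomorphic maps from open subsets of $G_0\times\D$ to $M$. Let $W_0$ be its connected component containing the germs of $f$. This is a Riemann domain over $G_0\times\D$ that contains a copy of $G_0\times A$, and $f$ extends to it tautologically. Along that copy we glue in the \emph{cap}
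\[
 G_0\times\bigl(\PP^1\setminus\{|w|\leq a\}\bigr).
\]
We obtain a manifold $W$ and a local biholomorphism
\[
 p=(z,w):W\longrightarrow G_0\times\PP^1 .
\]
Only points of the cap lie over $\{|w|\geq1\}$. We write $W(S)=z^{-1}(S)$ for $S\subset G_0$, and $W_z$ for a fibre. The fibres may be disconnected. Forms on $G_0\times\PP^1$ are pulled back to $W$ without change of notation. Put
\[
 \kappa=dd^c|z|^2,\qquad \beta=\kappa+\omega_{\rm FS}(w),\qquad \Gamma=\kappa^{n-2}.
\]

Fix $a<a_1<a_2<1$. Let $\vartheta:W\to[0,1]$ be equal to $1$ off the cap. On the cap, let it be a smooth function of $w$ that equals $1$ for $|w|\leq a_1$ and $0$ for $|w|\geq a_2$. Since $G_0\times A$ is Stein with vanishing second Betti number, $f^*\omega_M=dd^ck$ there for a smooth function $k$. Define
\[
 \omega=\begin{cases}dd^c(\vartheta k)+C_0\beta&\text{on the cap},\\
 f^*\omega_M+C_0\beta&\text{elsewhere},\end{cases}
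 \qquad r=\vartheta\cdot(r_M\circ f).
\]
The form $\omega$ is smooth and closed. If $C_0$ is large, then on $W(G_1)$ we have
\begin{equation}\label{eq-omega}
 \omega\geq\beta+\vartheta f^*\omega_M,\qquad P(r)\leq C\omega .
\end{equation}

The metric $\omega$ need not be complete, because the continuation of $f$ may stop while its values stay bounded. The next lemma replaces completeness.

\begin{lemma}\label{lem-cutoff}
Let $K\subset W(\overline G)$ be compact and let $0<\eta<1$. There are an open set $N\subset W(G_1)$, a K\"ahler form $\omega'\geq\omega$ on $N$, and a function $\chi\in C_c^\infty(N)$ with $0\leq\chi\leq1$, such that
\[
 \chi=1\ \text{ and }\ \omega'\leq2\omega\ \text{ on }K,
 \qquad P(\chi)\leq\eta\,\omega'\ \text{ on }N\cap W(\overline G).
\]
\end{lemma}

\begin{proof}
Let $V\subset M$ be a coordinate ball. For $x\in f^{-1}(V)\subset W_0$, let $d_V(x)$ be the largest radius of a Euclidean ball in $G_0\times\D$, centred at $p(x)$, to which the germ $x$ extends with values in $V$. This is the boundary distance of the Riemann domain $f^{-1}(V)$. Each component of $f^{-1}(V)$ is a component of the set $\{|F|<1\}$ in the domain of existence, over $G_0\times\D$, of a vector-valued holomorphic function $F$. It is therefore pseudoconvex, and $-\log d_V$ is continuous and plurisubharmonic. If $V,V'$ are two coordinate balls and $L\subset V\cap V'$ is compact, the Cauchy estimates give
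\begin{equation}\label{eq-schwarz}
 d_{V'}\geq c\,d_V\quad\text{on }f^{-1}(L),\qquad c=c(V,V',L)>0 .
\end{equation}

Let $K_0$ be the compact part of the cap given by $z\in\overline G_1$ and $|w|\geq a_1$. Take $R$ so large that $r\leq R/4$ on $K$ and $r_M\circ f<R$ on $K_0\cap\supp\vartheta$. Cover $\{r_M\leq R\}$ by finitely many balls $V_i''\Subset V_i'\Subset V_i$. Choose $\theta_i\in C_c^\infty(V_i')$ with $0\leq\theta_i\leq1$ and $\theta_i=1$ on $V_i''$. By \eqref{eq-schwarz}, for a large constant $C_1$ the function
\[
 \max_{i:\,f(x)\in V_i'}\bigl(-\log d_{V_i}(x)+C_1\theta_i(f(x))\bigr)
\]
is continuous on $\{r_M\circ f<R\}\subset W_0$, and its $dd^c$ is at least $-Cf^*\omega_M$. Smoothing it by (F2) and adding a constant gives a smooth function $\psi\geq2$ with $dd^c\psi\geq-C(f^*\omega_M+\beta)$. An upper bound for $\psi(x)$ gives a lower bound for some $d_{V_i}(x)$. Note that
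\[
 dd^c(\psi-\log\psi)=(1-\psi^{-1})\,dd^c\psi+P(\log\psi).
\]
Put $N=\{r<R\}\cap W(G_1)$. For large $C_2$, the closed form
\[
 \tau=dd^c\bigl(\vartheta(\psi-\log\psi)\bigr)+C_2\omega
\]
satisfies $\tau\geq\omega$ on $N$ and $\tau\geq P(\log\psi)$ on $N\setminus K_0$.

Let $\varphi(z)$ be a smooth exhaustion of $G_1$. We claim that
\[
 g=\tau+P\bigl(1/(R-r)\bigr)+P(\varphi)
\]
is complete on $N$. Along a path of finite $g$-length, $r$ stays away from $R$ and $z$ stays away from $\partial G_1$. If the path accumulates at a point of $K_0$, it converges to that point. Otherwise $\psi$ is bounded on a tail of the path. Each point of this tail is then the centre of a univalent ball of fixed radius in $W_0$. As the tail has finite Euclidean length, it converges. In both cases the limit lies in $N$, which proves the claim.

Take $s$ for $(N,g)$ as in (F1). On $\{r\leq R/2\}\cap W(\overline G)$ we have $g\leq C_R\tau$, and hence $P(s)\leq C_R\tau$. Let $\chi_0:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Put $\chi=\chi_0(2r/R)\chi_0(s/t)$. Over $\overline G$,
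\[
 P(\chi)\leq CR^{-2}\omega+CC_Rt^{-2}\tau,
\]
where $C$ does not depend on $R$ or $t$. First choose $R$ with $CR^{-2}\leq\eta$. Next put $\omega'=\omega+\lambda\tau$, with $\lambda>0$ so small that $\lambda\tau\leq\omega$ on $K$. Finally take $t$ large.
\end{proof}

\subsection{Energy estimate}\label{subsec-energy}
Fix a smooth nonzero form $\sigma$ on $\PP^1$, supported in $\{|w|>1\}$, with $0\leq\sigma\leq\omega_{\rm FS}$. Put $m=\int_{\PP^1}\sigma$. For $0<\eps<1$ and a real function $v$, define
\[
 \Theta(v)=\eps^{-1}P(v)+v^2\omega-2v\sigma,\qquad
 J_z(v)=\int_{W_z}\Theta(v),\qquad
 \delta_\eps(z)=\inf_{v\in C_c^\infty(W_z)}J_z(v).
\]
Since $\sigma\leq\omega$, we have $\Theta(v)\geq-\sigma$. Thus $-m\leq\delta_\eps\leq0$, and $\delta_\eps$ increases as $\eps$ decreases. Also $\delta_\eps$ is the infimum of the continuous functions $z\mapsto J_z(v)$ with $v\in C_c^\infty(W(G_1))$, and countably many $v$ suffice.

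We write $dV=\kappa^{n-1}$ on $G$, and normalize the Laplacian by $dd^c\rho\wedge\Gamma=\Delta\rho\,dV$.

\begin{lemma}\label{lem-energy}
Let $\rho\in C_c^\infty(G)$ with $\rho\geq0$. For each $0<\eps<1$ there is a smooth function $v$ on $W(G)$, whose support is proper over $G$, such that
\begin{gather}
 \int_G|J_z(v)-\delta_\eps(z)|\,dV\leq\eps,\label{eq-a}\\
 \int_{W(G)}\rho\,P(v)\wedge\omega\wedge\Gamma
 \leq\int_G\delta_\eps\,\Delta\rho\,dV+C_\rho\,\eps .\label{eq-b}
\end{gather}
The constant $C_\rho$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
\emph{Step 1: a Dirichlet problem.}
There are $v_1,\dots,v_l\in C_c^\infty(W(G_1))$ with
\[
 \int_G\min_iJ_z(v_i)\,dV<\int_G\delta_\eps\,dV+\eps/4.
\]
Partition $G$ into Borel sets according to which $i$ gives the minimum. Approximate their indicator functions, boundedly and almost everywhere, by functions $\theta_i\in C_c^\infty(G)$. For fixed $z$, the quantity $J_z(\sum\theta_i(z)v_i)$ is a quadratic polynomial in the numbers $\theta_i(z)$, with bounded coefficients. We thus obtain $v_0\in C_c^\infty(W(G))$ with
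\[
 \int_GJ_z(v_0)\,dV\leq\int_G\delta_\eps\,dV+\eps/4 .
\]

Apply Lemma \ref{lem-cutoff} to $K=\supp v_0\cup(\supp\sigma\cap W(\overline G))$, with $\eta$ to be chosen last. Choose an open set $N''$ with $\supp\chi\subset N''\Subset N$, and put
\[
 N'=N''\cap W(G),\qquad \widehat\omega=\omega'+t\kappa\quad(t>0).
\]
The $(n-1,n-1)$-form $\widehat\omega\wedge\Gamma$ is closed and strictly positive. Hence
\[
 I(u)=\int_{N'}\Theta(u)\wedge\widehat\omega\wedge\Gamma
\]
has a minimizer $u$ in $W_0^{1,2}(N')$, and $u$ is smooth in $N'$. Put
\[
 \xi=u\omega-\sigma,\qquad \gamma=\eps^{-1}dd^cu-\xi .
\]
The Euler--Lagrange equation is
\begin{equation}\label{eq-EL}
 \gamma\wedge\widehat\omega\wedge\Gamma=0 .
\end{equation}

Since $\Theta(u)\geq-\sigma$ and $\omega\leq\omega'\leq2\omega$ on $K$, we have
\[
 t\int_GJ_z(u)\,dV-C\leq I(u)\leq I(v_0)\leq t\int_GJ_z(v_0)\,dV+C,
\]
where $C$ is independent of $t$ and $\eta$. We now fix $t$, independently of $\eta$, so that
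\begin{equation}\label{eq-near-min}
 \int_GJ_z(u)\,dV\leq\int_G\delta_\eps\,dV+\eps/2 .
\end{equation}
In the rest of the proof, implied constants may depend on $\eps$, $\rho$ and $t$, but not on $\eta$. Testing \eqref{eq-EL} against $u$ and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-apriori}
 \int_{N'}\bigl(\eps^{-1}P(u)+u^2\omega\bigr)\wedge\widehat\omega\wedge\Gamma
 \leq\int_{N'}\sigma\wedge\widehat\omega\wedge\Gamma=O(1).
\end{equation}

\emph{Step 2: pointwise inequalities.}
Put $\mu=\widehat\omega^2\wedge\Gamma$. For real $(1,1)$-forms define $Q(\alpha,\alpha')=\alpha\wedge\alpha'\wedge\Gamma/\mu$. If $\kappa$ were positive definite, $Q$ would have exactly one positive eigenvalue, by the Hodge--Riemann relations. Passing to a limit shows that $Q$ has at most one. As $Q(\widehat\omega,\widehat\omega)=1$, the formula
\[
 \|\alpha\|^2=2Q(\alpha,\widehat\omega)^2-Q(\alpha,\alpha)
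\]
defines a seminorm, and $|Q(\alpha,\alpha')|\leq\|\alpha\|\,\|\alpha'\|$. If $\alpha\geq0$, then $\|\alpha\|\leq\sqrt2\,Q(\alpha,\widehat\omega)$.

Write $e(g)=Q(P(g),\widehat\omega)$. For real functions $g,h$ and $\lambda>0$, the $(1,1)$-part of $dg\wedge d^ch$ equals $\frac14\bigl(P(\lambda g+h/\lambda)-P(\lambda g-h/\lambda)\bigr)$. Optimizing in $\lambda$ gives
\begin{equation}\label{eq-CS}
 |dg\wedge d^ch\wedge\alpha\wedge\Gamma|\leq\sqrt{2e(g)e(h)}\,\|\alpha\|\,\mu
\end{equation}
for every real $(1,1)$-form $\alpha$. We have $e(\chi)\leq\eta$ and $e(\rho)=O(1)$. Write $\Theta=\Theta(u)$. Since $\sigma\leq\omega\leq\widehat\omega$, the bound \eqref{eq-apriori} yields
\begin{equation}\label{eq-integrable}
 \int_{N'}\bigl(e(u)+\|\xi\|^2+\|\Theta\|\bigr)\,\mu=O(1).
\end{equation}

The forms $\omega$ and $\sigma$ are closed, and $d^cP(u)=-d^cu\wedge dd^cu$. Therefore
\begin{equation}\label{eq-identity}
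 d^c\Theta=d^cu\wedge(\xi-\gamma),\qquad
 dd^c\Theta=\eps(\xi^2-\gamma^2)+2P(u)\wedge\omega .
\end{equation}
By \eqref{eq-EL}, $-\gamma^2\wedge\Gamma=\|\gamma\|^2\mu$. Moreover $\sigma^2=0$, so that
\[
 \xi^2\wedge\Gamma\geq(u^2-2u)\,\omega\wedge\sigma\wedge\Gamma\geq-\omega\wedge\sigma\wedge\Gamma .
\]
We conclude that
\begin{equation}\label{eq-positive}
 dd^c\Theta\wedge\Gamma\geq\eps\|\gamma\|^2\mu+2P(u)\wedge\omega\wedge\Gamma-\eps\,\omega\wedge\sigma\wedge\Gamma .
\end{equation}

\emph{Step 3: integration by parts.}
The function $\chi^2\rho$ has compact support in $N'$. By Stokes' theorem,
\begin{align*}
 \int\chi^2dd^c\rho\wedge\Theta\wedge\Gamma
 &=\int\chi^2\rho\,dd^c\Theta\wedge\Gamma
 +\int\rho\,d(\chi^2)\wedge d^c\Theta\wedge\Gamma\\
 &\quad-\int d(\chi^2)\wedge d^c\rho\wedge\Theta\wedge\Gamma .
\end{align*}
The last integral is $O(\sqrt\eta)$, by \eqref{eq-CS} and \eqref{eq-integrable}. By \eqref{eq-CS} and \eqref{eq-identity}, the second integrand on the right has absolute value at most
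\[
 2\rho\chi\sqrt{2\eta\,e(u)}\,(\|\xi\|+\|\gamma\|)\,\mu
 \leq\eps\rho\chi^2\|\gamma\|^2\mu+O(\sqrt\eta)\bigl(e(u)+\|\xi\|^2\bigr)\mu .
\]
The term containing $\gamma$ is absorbed by \eqref{eq-positive}. With $j(z)=\int_{W_z}\chi^2\Theta$, we obtain
\begin{equation}\label{eq-j}
 \int_Gj\,\Delta\rho\,dV\geq2\int\rho\chi^2P(u)\wedge\omega\wedge\Gamma
 -\eps\int\rho\,\omega\wedge\sigma\wedge\Gamma-O(\sqrt\eta).
\end{equation}

\emph{Step 4: conclusion.}
Put $v=\chi u$. This function is smooth on $W(G)$ with support proper over $G$, so $J_z(v)\geq\delta_\eps(z)$. By \eqref{eq-apriori},
\begin{equation}\label{eq-error}
 \int u^2P(\chi)\wedge\omega\wedge\Gamma\leq\eta\int u^2\,\widehat\omega\wedge\omega\wedge\Gamma=O(\eta).
\end{equation}
Since $\chi=1$ on $\supp\sigma$, we have $\Theta(v)-\chi^2\Theta=\eps^{-1}(P(\chi u)-\chi^2P(u))$. Using $\kappa\leq\omega$, \eqref{eq-apriori} and \eqref{eq-error}, we find
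\[
 \int_G|J_z(v)-j(z)|\,dV=O(\sqrt\eta).
\]
Also $j(z)\leq J_z(u)$, because $\Theta\geq0$ where $\chi<1$. For small $\eta$, \eqref{eq-near-min} now gives \eqref{eq-a} and $\int_G|j-\delta_\eps|\,dV\leq\eps$. Finally, $P(v)\leq2\chi^2P(u)+2u^2P(\chi)$. Thus \eqref{eq-b} follows from \eqref{eq-j} and \eqref{eq-error} when $\eta$ is small.
\end{proof}

\section{Proofs of the extension theorems}\label{sec-proofs}

\subsection{Extension outside a polar set}\label{subsec-polar}
We keep the notation of Section \ref{sec-energy}. Let $W'$ be the component of $W(G')$ that contains the cap over $G'$.

\begin{lemma}\label{lem-polar}
The map $p$ sends $W'$ biholomorphically onto $(G'\times\PP^1)\setminus E'$, where $E'\subset G'\times\{|w|\leq a\}$ is closed and polar. The coefficients of $\omega$ are locally integrable on $G'\times\PP^1$ and define a closed positive current $T$.
\end{lemma}

\begin{proof}
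\emph{Step 1: the maximum principle.}
Let $\delta_0=\lim_{\eps\to0}\delta_\eps\leq0$. The left side of \eqref{eq-b} is nonnegative, so $\int\delta_0\Delta\rho\,dV\geq0$ for all $\rho\geq0$. Thus $\delta_0$ agrees almost everywhere on $G$ with a subharmonic function.

By the hypothesis of Proposition \ref{prop-local}, for almost every $z\in U$ the fibre $W_z$ contains a copy of $\PP^1\setminus E_z$ with $E_z$ compact and polar, and this copy has finite $\omega$-area $A_z$. There are cutoff functions on $\PP^1\setminus E_z$ that equal $1$ on $\supp\sigma$, take values in $[0,1]$, and have arbitrarily small Dirichlet integral. Multiplying them by $m/A_z$ shows that $\delta_\eps(z)\leq-m^2/A_z$ for all $\eps$. By the strong maximum principle, there is $c>0$ with
\begin{equation}\label{eq-negative}
 \delta_0\leq-c\quad\text{almost everywhere on }G'.
\end{equation}

\emph{Step 2: cutoff functions of small energy.}
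Choose $\rho\geq0$ with $\rho=1$ on $G'$. Let $v_j$ be given by Lemma \ref{lem-energy} for a sequence $\eps_j\to0$. Since $2v\sigma\leq\frac12v^2\omega+2\sigma$, the estimates \eqref{eq-a} and \eqref{eq-b} imply
\begin{equation}\label{eq-bounds}
 \int_{W(G')}\bigl(\eps_j^{-1}P(v_j)+v_j^2\omega\bigr)\wedge\kappa^{n-1}\leq C,
 \qquad\int_{W(G')}P(v_j)\wedge\omega\wedge\Gamma\leq C .
\end{equation}
As $\omega\geq\beta$, the sequence is bounded in $W^{1,2}_{\rm loc}(W(G'))$. After passing to a subsequence, $v_j\to v$ in $L^2_{\rm loc}$ and almost everywhere. The first bound shows that $v$ is locally constant on almost every fibre, and that $\int v^2\omega\wedge\kappa^{n-1}<\infty$.

Let $W_z^0$ be the component of $W_z$ that meets the cap. The union $W^0$ of the $W_z^0$ over $z\in G'$ is an open subset of $W'$. Let $b(z)$ be the value of $v$ on $W_z^0$. We have $J_z(v_j)\geq-2\int_{W_z}v_j\sigma$, and $J_z(v_j)\to\delta_0$ in $L^1$. Hence \eqref{eq-negative} gives
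\[
 b(z)\geq b_0:=c/(2m)
\]
almost everywhere. Testing $\delta_{\eps_j}(z)$ with the restriction of $v_j$ to $W_z^0$ gives
\[
 \int_{W_z\setminus W_z^0}v_j^2\,\omega\leq J_z(v_j)-\delta_{\eps_j}(z).
\]
So $v=0$ almost everywhere off $W^0$.

The functions $\chi_j=\min\{\max\{v_j/b_0,0\},1\}$ are therefore bounded in $W^{1,2}_{\rm loc}$, and they converge almost everywhere to the indicator function of $W^0$. An indicator function in $W^{1,2}_{\rm loc}$ is constant on each component. Thus $W^0$ has full measure in $W'$, and
\begin{equation}\label{eq-vertical}
 \int_{W'}\omega\wedge\kappa^{n-1}\leq b_0^{-2}\int_{W'}v^2\omega\wedge\kappa^{n-1}<\infty .
\end{equation}
By \eqref{eq-bounds}, $d\chi_j\to0$ weakly in the Hilbert space defined by $\omega\wedge\Gamma$ on $W'$. After taking convex combinations, we have locally Lipschitz functions $\chi_j:W'\to[0,1]$, with supports proper over $G'$, such that
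\begin{equation}\label{eq-parabolic}
 \chi_j\to1\ \text{almost everywhere},\qquad\int_{W'}P(\chi_j)\wedge\omega\wedge\Gamma\to0 .
\end{equation}

\emph{Step 3: finite mass and univalence.}
On $\PP^1$ write $\omega_{\rm FS}=c_1\sigma+dd^cg$ with $g$ smooth. Let $\theta\in C_c^\infty(G')$ and put
\[
 X_j=\int_{W'}(\theta\chi_j)^2\,\omega_{\rm FS}\wedge\omega\wedge\Gamma .
\]
By \eqref{eq-vertical} and \eqref{eq-parabolic}, the integrals $\int P(\theta\chi_j)\wedge\omega\wedge\Gamma$ are bounded. Integrating the term containing $dd^cg$ by parts, and using $P(g)\leq C\omega_{\rm FS}$, we get $X_j\leq C+C\sqrt{X_j}$. So $X_j$ is bounded. Since $\beta^{n-1}=\kappa^{n-1}+(n-1)\,\omega_{\rm FS}\wedge\Gamma$, it follows that
\begin{equation}\label{eq-mass}
 \int_{W'\cap W(L)}\omega\wedge\beta^{n-1}<\infty\quad\text{for each compact }L\subset G'.
\end{equation}
In particular, $W'\cap W(L)$ has finite $\beta$-volume. For each test form $\alpha$ of degree $2n-1$ on $G'\times\PP^1$, \eqref{eq-parabolic} gives
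\[
 \int_{W'}p^*d\alpha=-\lim_j\int_{W'}d\chi_j\wedge p^*\alpha=0 .
\]
Hence the number of preimages under $p|_{W'}$ is almost everywhere constant. It equals $1$ over $\{|w|>1\}$. As $p$ is open, it is injective on $W'$, and the complement $E'$ of its image has measure zero. The functions $1-\chi_j$ equal $1$ near $E'$ and tend to $0$ in $W^{1,2}_{\rm loc}(G'\times\PP^1)$. Thus $E'$ is polar. By \eqref{eq-mass}, $\omega$ defines a positive current $T$.

\emph{Step 4: closedness.}
Let $\Gamma'$ be a positive $(n-2,n-2)$-form with constant coefficients on $\C^{n-1}$, so that $\Gamma'\leq C\Gamma$. For each test $1$-form $\alpha$, the Cauchy--Schwarz inequality together with \eqref{eq-parabolic} and \eqref{eq-mass} gives
\[
 \int d\alpha\wedge T\wedge\Gamma'=-\lim_j\int d\chi_j\wedge\alpha\wedge\omega\wedge\Gamma'=0 .
\]
On $G'\times\C$, the forms $\Gamma'\wedge d\bar z_k$ and $\Gamma'\wedge d\bar w$ span all constant $(n-2,n-1)$-forms without the factor $dw$. So the contraction of $\partial T$ with $\partial/\partial w$ vanishes. Since $\partial\partial T=0$, Cartan's formula shows that $\partial/\partial w$ annihilates the coefficients of $\partial T$. These coefficients vanish for $|w|>a$, and hence everywhere. As $T$ is real, it is closed.
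\end{proof}

\subsection{Pluripolarity of the exceptional set}\label{subsec-pluripolar}
By Lemma \ref{lem-polar}, $f$ is holomorphic on $(G'\times\D)\setminus E'$. Let $B$ be a small ball in $G'\times\{|w|<a_1\}$, and put $h=r_M\circ f$ on $B\setminus E'$. We can write $T=dd^c\phi$ on $B$, where $\phi$ is plurisubharmonic and smooth off $E'$. By \eqref{eq-omega} and (F3),
\begin{equation}\label{eq-h}
 h\in W^{1,2}_{\rm loc}(B),\qquad P(h)\leq f^*\omega_M\leq dd^c\phi .
\end{equation}
Fix a smooth radial probability density on $\C^n$ that is compactly supported and positive on the closed unit ball. Let $h_s$ and $\phi_s$ denote the convolutions with its dilate of scale $s$.

The first lemma is a variant of Vigny's capacity estimate \cite{Vi07}. We include the proof.

\begin{lemma}\label{lem-capacity}
The set of $x\in B$ with $\lim_{j\to\infty}h_{2^{-j}}(x)=+\infty$ is pluripolar.
\end{lemma}

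\begin{proof}
Fix balls $B'\Subset B''\Subset B$, and let $\beta_0$ be the Euclidean K\"ahler form. Choose $\theta_0,\dots,\theta_n\in C_c^\infty(B'')$ with values in $[0,1]$, such that $\theta_{k-1}=1$ on $\supp\theta_k$ and $\theta_n=1$ on $B'$. By Jensen's inequality, $P(h_s)\leq dd^c\phi_s$. For small $s$ and $R>1$, the function $g=\min\{h_s/R,1\}$ thus satisfies $P(g)\leq R^{-2}dd^c\phi_s$.

Let $u$ be smooth and plurisubharmonic near $\supp\theta_0$, with $0\leq u\leq1$. Put
\[
 I_k=\int(\theta_kg)^2(dd^cu)^k\wedge\beta_0^{n-k},\qquad S_k=(dd^cu)^{k-1}\wedge\beta_0^{n-k}.
\]
Then $I_0\leq CR^{-2}$. The Chern--Levine--Nirenberg inequalities \cite[Chapter III, \S3]{Dem12} bound the integrals of $P(u)\wedge S_k$ and $dd^c\phi_s\wedge S_k$ over $\supp\theta_k$, uniformly in $u$ and $s$. Integration by parts therefore gives
\[
 I_k\leq C\Bigl(\int P(\theta_kg)\wedge S_k\Bigr)^{1/2}\leq C\bigl(I_{k-1}+R^{-2}\bigr)^{1/2}.
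\]
Hence $I_n\leq CR^{-2^{1-n}}$. By regularization, the open set $\{h_s>R\}\cap B'$ has capacity at most $CR^{-2^{1-n}}$ in $B''$, uniformly in $s$. The same bound holds for the increasing union $\bigcup_k\bigcap_{j\geq k}\{h_{2^{-j}}>R\}\cap B'$. Now let $R\to\infty$ and apply (F4).
\end{proof}

\begin{lemma}\label{lem-regular}
Let $x\in B$. If $\phi(x)>-\infty$ and $\liminf_{s\to0}h_s(x)<\infty$, then $f$ extends holomorphically to a neighbourhood of $x$.
\end{lemma}

\begin{proof}
Take $x=0$, and put $\nu(s)=s^{2-2n}\int_{|y|<s}dd^c\phi\wedge\beta_0^{n-1}$. Since $\phi(0)>-\infty$, we have $\nu(s)\to0$. Consider the discs $\zeta\mapsto\zeta q$, $\zeta\in\overline\D$, with $|q|<s$. By (F3), the boundary circle avoids $E'$ for almost every $q$. Let $\ell(q)$ be the length of its image under $f$, and let $\mathfrak m(q)$ be the mass of $dd^c\phi(\zeta q)$ on $\D$. Averaging over $|q|<s$, we have:
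\begin{itemize}
\item the mean of $h(q)$ is at most $Ch_s(0)$;
\item the mean of $\ell(q)^2$ is at most $C\nu(s)$, by \eqref{eq-h};
\item the mean of $\mathfrak m(q)$ is at most $C\nu(s)$, by Crofton's formula.
\end{itemize}
So there is a constant $C_1$ with the following property. For every $\eta>0$ some $q\neq0$ has boundary circle disjoint from $E'$ and satisfies
\begin{equation}\label{eq-disc}
 h(q)\leq C_1,\qquad\ell(q)<\eta,\qquad\mathfrak m(q)<\eta .
\end{equation}

Let $K\subset M$ be the closed $1$-neighbourhood of $\{r_M\leq C_1\}$, which is compact. Choose $0<d<1$ so that each closed ball $\overline B(y,d)$ with $y\in K$ lies in a coordinate chart. There is a constant $C_K$ such that, for each $y\in K$, we can find a function $\Psi_y\leq0$ with the following properties. It is supported in $B(y,d/2)$, it equals $\log|\cdot-y|$ near $y$ in local coordinates, and $dd^c\Psi_y\geq-C_K\omega_M$. Fix $\eta<\min\{d/4,\pi/C_K\}$, take $q$ as in \eqref{eq-disc}, and put $y_0=f(q)$.

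For small $b\perp q$, put $f_b(\zeta)=f(b+\zeta q)$ and $\phi_b(\zeta)=\phi(b+\zeta q)$. The map $f_b$ is holomorphic near $\partial\D$ and sends $\partial\D$ into $B(y_0,d/4)$. The mass of $dd^c\phi_b$ on $\D$ is a boundary integral of $d^c\phi_b$, so it remains less than $\eta$. For almost every such $b$, the map $f_b$ is holomorphic on $\D\setminus E_b$ with $E_b$ compact and polar.

We claim that the image of this $f_b$ lies in $B(y_0,d)$. If not, then by connectedness there is $\zeta_0\in\D\setminus E_b$ such that $y=f_b(\zeta_0)$ has distance $d$ from $y_0$. The function $\Psi_y\circ f_b+C_K\phi_b$ is subharmonic on $\D\setminus E_b$ and bounded above, so it extends subharmonically to $\D$. It equals $C_K\phi_b$ near $\partial\D$, so its total Riesz mass is less than $C_K\eta<\pi$. But it has a logarithmic pole at $\zeta_0$, of mass at least $\pi$. This contradiction proves the claim.

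By continuity, $f$ maps a neighbourhood of $0$, with $E'$ removed, into $\overline B(y_0,d)$. It therefore extends across $E'$ there, by (F3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-local}]
Let $E\subset E'$ be the closed set of points near which $f$ has no holomorphic extension. By Lemma \ref{lem-regular}, $E$ is locally contained in the union of $\{\phi=-\infty\}$ and the set in Lemma \ref{lem-capacity}. So $E$ is pluripolar. Near $E'$ we have $f^*\omega_M=T-C_0\beta$ almost everywhere, and this current is closed. Hence $f$ is admissible on $G'\times\D$.
\end{proof}

\subsection{Proofs of the main results}\label{subsec-main}
We first allow the exceptional set to meet the whole Hartogs figure.

\begin{lemma}\label{lem-figure}
Let $H=(\D^{n-1}\times A)\cup(U\times\D)$, where $U\subset\D^{n-1}$ is a polydisc centred at $0$. Every admissible map $f$ on $H$ extends admissibly to $\D^n$.
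\end{lemma}

\begin{proof}
Let $E_0$ be the exceptional set of $f$. By (F4), $E_0\subset\{\psi=-\infty\}$ for a plurisubharmonic function $\psi\not\equiv-\infty$ on $\C^n$. Fix a concentric polydisc $G\Subset\D^{n-1}$. For small $b\in\C^{n-1}$, put $\iota_b(z,w)=(z+bw,w)$. Then $f\circ\iota_b$ is admissible on $(G\times A)\cup(U'\times\D)$, for some neighbourhood $U'$ of $0$.

Let $S_b$ be the closed set of $z\in G$ such that every circle $\iota_b(\{z\}\times\{|w|=t\})$ with $a<t<1$ meets $E_0$. A polar set in $\C$ misses almost every circle centred at $0$. Thus $\psi\circ\iota_b(z,\cdot)\equiv-\infty$ for $z\in S_b$. Hence $S_b$ is pluripolar, and $G\setminus S_b$ is connected.

Consider the points of $G\setminus S_b$ having a neighbourhood $V$ such that $f\circ\iota_b$ extends admissibly from $V\times A$ to $V\times\D$. They form a nonempty open set. It is also closed in $G\setminus S_b$. Indeed, at a limit point we can choose a circle that avoids $E_0$, and apply Proposition \ref{prop-local} to a thin annulus around this circle, over a small ball. So $f$ extends admissibly to $\iota_b((G\setminus S_b)\times\D)$.

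The discs of directions $(b,1)$ through a given point $x\in G\times\D$ fill a set with interior points. Hence $\psi\not\equiv-\infty$ on one of them, and $x$ lies in one of the sets just obtained. Any two of these sets intersect in a convex domain minus a closed pluripolar set, and the two extensions agree on the part of it in $\{|w|>a\}$. By the identity theorem, they glue. We finish by letting $G$ exhaust $\D^{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-maps} and \ref{thm-domains}]
Both statements are trivial in dimension one. Let $\Omega$ be a domain in a manifold $X$ of dimension $n\geq2$, and let $f:\Omega\to M$ be holomorphic. By the identity theorem, the \'etale space of germs of admissible maps on $X$ is Hausdorff. Let $\pi:\mathcal D\to X$ be its component containing the germs of $f$. The tautological map $F$ is admissible on $\mathcal D$. Its exceptional set $\mathcal E$ consists of the germs that are not holomorphic.

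Let $B\subset X$ be a coordinate ball, and let $\iota:H\to\pi^{-1}(B)$ be an open embedding of a Hartogs figure. The map $\pi\circ\iota$ extends to a holomorphic map $\D^n\to B$. The extension is locally biholomorphic, because the reciprocal of the Jacobian also extends. By Lemma \ref{lem-figure}, $F\circ\iota$ extends admissibly to $\D^n$. Transporting its germs to $B$ gives a holomorphic extension $\D^n\to\pi^{-1}(B)$ of $\iota$. By (F5), $\mathcal D$ is locally Stein over $X$.

If $X$ is Stein, then so is $\mathcal D$, again by (F5). The inclusion $\Omega\to\mathcal D$ then extends to a holomorphic map $\widetilde\Omega\to\mathcal D$. This map commutes with the projections to $X$, so it is locally biholomorphic. Pulling back $F$ proves Theorem \ref{thm-maps}.

For Theorem \ref{thm-domains}, take $(M,\omega_M)=(\Omega,\omega)$ and $f=\mathrm{id}$. Regarded as a map into $X$, the map $F$ equals $\pi$ on the connected set $\mathcal D\setminus\mathcal E$. Thus every point of $\mathcal D\setminus\mathcal E$ is the germ of the identity at a point of $\Omega$. So $\pi$ maps this dense open set bijectively onto $\Omega$. It follows that $\pi$ is injective on $\mathcal D$, and $D=\pi(\mathcal D)$ has the required properties.
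\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-stein}]
The domain $D$ of Theorem \ref{thm-domains} is Stein, so the projection $\widetilde\Omega\to X$ takes values in $D$. The preimage of $\Omega$ is the complement of a closed pluripolar set, and is therefore connected and dense. The copy of $\Omega$ in $\widetilde\Omega$ is open and closed in this preimage, so the two coincide. Hence the projection is injective, and $\Omega\subset\widetilde\Omega\subset D$. If $X\setminus\Omega$ is compact, then $\widetilde\Omega=X$ by Hartogs' theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-proj}]
A locally Stein domain $D\neq\PP^n$ is Stein \cite{Tk64}. The set $D\setminus\Omega$ is closed in $D$ and polar. Locally there are thus cutoff functions that vanish near it and tend to $1$ in $W^{1,2}$. Using them, we see that an equation $\bar\partial u=g$ between $L^2$ forms on $\Omega$ persists on $D$. So the two $L^2$ complexes coincide.

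Note that $\PP^n\setminus\Omega$ is pluripolar exactly when $\PP^n\setminus D$ is. For a pseudoconvex domain $D\neq\PP^n$ and $1\leq p\leq n$, Takakura \cite[Theorem 1.1]{Ta26} proved that $H^{p,p}_{(2)}(D)=0$ if and only if $\PP^n\setminus D$ is not pluripolar. For $D=\PP^n$ this group is $\C$. The last assertion follows.
\end{proof}

\section{A complete K\"ahler domain whose complement bounds a disc}\label{sec-example}

The curve in Theorem \ref{thm-sharp} is the boundary of a closed analytic disc that is complete pluripolar. We need two observations. The first is a lacunary construction in the manner of \cite{DF82b,LMP92}.

\begin{observation}\label{obs-disc}
There is a function $g$, holomorphic on $\D$ and smooth on $\overline\D$, whose graph $F\subset\C^2$ over $\overline\D$ equals $\{\psi=-\infty\}$ for a plurisubharmonic function $\psi$ on $\C^2$. We may take $\psi$ smooth off $F$ and tending to $+\infty$ at infinity.
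\end{observation}

\begin{proof}
Put $n_1=1$ and $n_{j+1}=(j+1)2^jn_j$. Let $g(z)=\sum_je^{-n_j/j}z^{n_j}$, with partial sums $g_j$. All derivatives of the series converge uniformly on $\overline\D$. The functions
\[
 u_j=\max\bigl\{n_j^{-1}\log|w-g_j(z)|,\,-2^j\bigr\}
\]
are plurisubharmonic and locally uniformly bounded above. On $F$ we have $|w-g_j|\leq2e^{-2^jn_j}$, so $u_j\leq-2^j+\log2$. At a point off $F$, either $|z|\leq1$ and $u_j\to0$, or $|z|>1$ and $|g_j(z)|\to\infty$. Hence $\sum_j2^{-j}u_j$ is plurisubharmonic and equals $-\infty$ exactly on $F$. By Col\c toiu \cite{Col90}, a closed complete pluripolar set in a Stein manifold is the $-\infty$ set of a plurisubharmonic function that is smooth off the set. It remains to add a rapidly growing convex function of $|z|^2+|w|^2$.
\end{proof}

Put $E=F\cap\{|z|=1\}$. The second observation uses Grauert's idea \cite{Gra56} that a complete metric can have a bounded potential.

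\begin{observation}\label{obs-barrier}
Let $V$ be a neighbourhood of $E$, let $K\subset\C^2$ be compact, and let $\eta>0$. There are $\chi\in C_c^\infty(V)$ and a continuous plurisubharmonic function $\phi$ on $\C^2$ such that $0\leq\chi\leq1$, $\chi=1$ near $E$, $P(\chi)\leq dd^c\phi$, and $0\leq\phi\leq C_K\eta$ on $K$. Here $C_K$ depends only on $K$ and $\psi$.
\end{observation}

\begin{proof}
Let $I$ be an interval of the form $(-c,0)$ or $(-\infty,-c)$. Since $\int_Ids/|s|=\infty$, there is a smooth monotone function $\lambda$ with limits $0$ and $1$, whose derivative has compact support in $I$ and satisfies $\int|s|\lambda'(s)^2\,ds<\eta$. Put
\[
 k_\lambda(t)=\int\max\{t-s,0\}\,\lambda'(s)^2\,ds .
\]
This function is convex, nondecreasing, zero near $-\infty$, and less than $\eta$ on $(-\infty,0]$. Since $k_\lambda''=(\lambda')^2$, we have $dd^ck_\lambda(u)\geq P(\lambda(u))$ for $u=\log|z|$ and for $u=\psi$.

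Choose $c$ with $F\cap\{\log|z|\geq-c\}\subset V$, and take an increasing $\lambda_1$ for $I=(-c,0)$. Let $N$ be a bounded neighbourhood of $F$ on whose closure $k_{\lambda_1}(\log|z|)<2\eta$. Choose $t>0$ so small that $t\psi>-\eta$ off $N$ and $t\psi\leq\eta$ on $K$. Then
\[
 \phi_1=\begin{cases}\max\{k_{\lambda_1}(\log|z|),\,t\psi+3\eta\}&\text{on }N,\\
 t\psi+3\eta&\text{off }N\end{cases}
\]
is continuous and plurisubharmonic, and $0\leq\phi_1\leq4\eta$ on $K$. It equals $k_{\lambda_1}(\log|z|)$ on a neighbourhood $N'$ of $F$.

Choose $c'\geq1$ so large that $\{\psi\leq-c'\}\subset N'$ and $\{\psi\leq-c',\ \log|z|\geq-c\}\subset V$. Take a decreasing $\lambda_2$ for $I=(-\infty,-c')$. Then $k_{\lambda_2}(\psi)\leq\eta(1+\max\{\psi,0\})$. The functions
\[
 \chi=\lambda_1(\log|z|)\,\lambda_2(\psi),\qquad\phi=2\phi_1+2k_{\lambda_2}(\psi)
\]
have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
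Apply Observation \ref{obs-barrier} inductively to obtain pairs $(\chi_j,\phi_j)$. We require that $\supp\chi_j$ lie within distance $1/j$ of $E$ and in the interior of $\{\chi_{j-1}=1\}$, and that $0\leq\phi_j\leq2^{-j}$ on the ball of radius $j$. Then $\phi=\sum_j\phi_j$ is continuous and plurisubharmonic. The function $r=\sum_j\chi_j$ is smooth on $\C^2\setminus E$ and tends to $+\infty$ at $E$. Since the $d\chi_j$ have disjoint supports,
\[
 P(r)=\sum_jP(\chi_j)\leq dd^c\phi .
\]
Applying (F2) to $\phi+2(|z|^2+|w|^2)$ on $\C^2\setminus E$ gives a K\"ahler form that dominates $P(r)+dd^c(|z|^2+|w|^2)$. This metric is complete.

By Hartogs' theorem, the only pseudoconvex domain containing $\Omega=\C^2\setminus E$ is $D=\C^2$. Suppose that a function is plurisubharmonic near a point of $E$ and equals $-\infty$ on $E$. Its restriction to the adjacent part of the disc $F$ is subharmonic, is bounded above, and tends to $-\infty$ along a boundary arc. This restriction is therefore identically $-\infty$. Hence $E=D\setminus\Omega$ is not complete pluripolar near any of its points.
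\end{proof}

\end{document}
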